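# Quadratic stochastic wave systems up to variance blowup and probabilistic criticality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local well-posedness of the three-dimensional stochastic wave–Klein–Gordon system with distinct speeds for noises of orders $\beta_1,\beta_2<1$ with $\beta_1+\beta_2<3/2$. The previous range was $\beta_1,\beta_2<1/8$. The new range is exactly the set where the system is probabilistically subcritical and its second Picard iterate exists. We also reach the variance blowup threshold for the scalar quadratic wave equation in dimensions three and four, and solve the two-speed system with space-time white noise in dimension four. The proof reduces well-posedness to second-moment bounds for trees and establishes these bounds to all orders.

## 1. Introduction

Let $X=\mathbb R^d$ or $\mathbb T^d$, with $d\ge3$. For $a\in\{1,2\}$ put $\bar a=3-a$, fix $c_a>0$ and $m_a\ge0$, and set
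$$\omega_a(k)=(m_a^2+c_a^2|k|^2)^{1/2},\qquad \Box_a=\partial_t^2+\omega_a(D)^2 .$$
We study
$$\Box_au_a=u_1u_2+\xi_a,\qquad \xi_a=p_a(D)W_a. \tag{1}$$
The $W_a$ are space-time white noises. The symbols $p_a$ are real and even, with
$$|p_a(k)|+\langle k\rangle|\nabla p_a(k)|\le C\langle k\rangle^{\beta_a}. \tag{2}$$
Either $W_1,W_2$ are independent, or $\Box_1=\Box_2$ and $\xi_1=\xi_2$. The second case is called *scalar*, since with equal data it is the equation $\Box u=u^2+\xi$. Put
$$\gamma_a=\tfrac{5-d}{2}-\beta_a .$$
The condition $\gamma_a>0$ is subcriticality for the probabilistic scaling of Deng, Nahmod and Yue [3]. Throughout, $\int dk$ is $(2\pi)^{-d}$ times Lebesgue or counting measure.

### Previous results

Gubinelli, Koch and Oh [4] solved the scalar equation on $\mathbb T^3$ for $\beta=0$. Oh and Okamoto [7] showed that its second Picard iterate diverges on $\mathbb T^d$ for $\beta\ge1-d/4$. This obstruction is called *variance blowup*; see [5, 8]. Well-posedness up to this threshold is known for $d=2$ (see [7], building on work of Deya), but to my knowledge not for $d\ge3$.

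For distinct speeds on $\mathbb R^3$, Zhao [10] proved local well-posedness when $\max\beta_a<1/8$ and left optimality open. A periodic fractional variant is treated in [11].

The whole subcritical range has been reached for nonlinear Schrödinger equations by the theory of random tensors [2]. As noted in [3], comparable results are missing for general dispersion relations.

### New results

Fix data $(u_a,\partial_tu_a)(0)\in H^{1-\beta_a}\times H^{-\beta_a}$. A *regularization*, indexed by $\Lambda=2,4,8,\dots$, consists of:

- data in $H^\infty$ converging to the given data;
- compactly supported real even symbols $p_a^\Lambda$ that satisfy (2) uniformly and equal $p_a$ for $|k|\le\Lambda$, with $p_1^\Lambda=p_2^\Lambda$ in the scalar case.

Let $\xi_a^\Lambda=p_a^\Lambda(D)W_a$, and let $\Psi_a^\Lambda$ solve $\Box_a\Psi_a^\Lambda=\xi_a^\Lambda$ with zero data. We consider two regimes.

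**(A)** $c_1\ne c_2$, $\gamma_1,\gamma_2>0$ and $\gamma_1+\gamma_2>1/2$. Here we set
$$q_a^\Lambda(k)=\frac{p_a^\Lambda(k)^2}{2c_a^2(c_{\bar a}^2-c_a^2)\langle k\rangle^4}.$$

**(B)** The speeds are arbitrary, and either $\gamma_1,\gamma_2>3/4$, or $d\ge4$ and $\gamma_1,\gamma_2>1/2$. Here we set $q_a^\Lambda=0$.

**Theorem 1.** *Assume (A) or (B), and let $\kappa_a^\Lambda=\int q_a^\Lambda\,dk$. There are deterministic continuous functions $C^\Lambda(t)$, independent of the data, with the following property. For every ball $B\subset\mathbb R^d$, or for $B=\mathbb T^d$, there is almost surely a time $T>0$ such that:*

1. *For every $\Lambda$, the system*
$$\Box_au_a=u_1u_2-t\kappa_1^\Lambda u_2-t\kappa_2^\Lambda u_1-C^\Lambda(t)+\xi_a^\Lambda \tag{3}$$
*with the regularized data has a unique continuous solution on the backward light cone of $[0,T]\times B$.*
2. *These solutions converge in $C([0,T];H^{-2}(B))$ as $\Lambda\to\infty$.*
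3. *The limit is independent of the regularization and is a locally Lipschitz function of the data.*

*In (B) with $\gamma_1,\gamma_2>3/4$, one may take the Wick constant $C^\Lambda=\mathbb E[\Psi_1^\Lambda\Psi_2^\Lambda]$. It vanishes for independent noises.*

**Proposition 2.** *Let $d=3$, $c_1\ne c_2$, $p_a=\langle k\rangle^{\beta_a}$ and $\beta_1+\beta_2\ge3/2$. Then $\Psi_1^\Lambda\Psi_2^\Lambda$ is not tight in $\mathcal D'((0,1)\times X)$, even after subtracting terms in the zeroth and first Wiener chaoses. Hence the second Picard iterate diverges.*

The main cases are:

| Problem | Previous range | Theorem 1 |
|---|---|---|
| $d=3$, distinct speeds | $\max\beta_a<1/8$ [10] | $\max\beta_a<1$ and $\beta_1+\beta_2<3/2$ |
| $d=3$, scalar | $\beta=0$ [4] | $\beta<1/4$ |
| $d=4$, scalar | | $\beta<0$ |
| $d=4$, distinct speeds | | includes space-time white noise |

For equal orders in three dimensions, the threshold is therefore $1/4$ for the scalar equation and $3/4$ for distinct speeds. Thresholds are meant in the sense of [7], namely divergence of the second Picard iterate. I do not prove non-convergence of the full solutions beyond them, and I make no claim when some $\gamma_a\le0$.

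### Method

The solution is a sum of frequency-labelled trees evaluated at a shifted noise $\xi+h$. A stopping rule keeps only trees whose number of leaves is sublinear in their total logarithmic frequency, so factorial losses are harmless. The discarded terms are smooth and are absorbed into $h$. Since $h$ is a Cameron–Martin shift, variance bounds for the trees control the whole fixed-point problem (Sections 2–3).

The variance bounds are proved by writing each Feynman diagram as a product of operators, in an order adapted to all frequency scales at once (Sections 4–8).

Several ingredients have precedents. Frequency-dependent truncation appears in [2], modulation decompositions in [1], the orientation of a graph as a product of operators in [6], and multiscale power counting in [9]. The nonresonance due to distinct speeds is the mechanism of [10].

Increasing $\beta_a$ weakens the assumptions on the noise and the data. So we may and do assume **$\gamma_a\le1/2$ in (A), and $\gamma_1=\gamma_2=\gamma\le1$ in (B).** We allow $\Lambda=\infty$ and often omit $\Lambda$. Constants are uniform in $\Lambda$ unless stated otherwise.

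## 2. Renormalized trees

Restrict the noises to $t\in[0,1]$ and let $\rho=1_{[0,1]}(t)$. Let $K_a$ be convolution in time with
$$\vartheta(t)1_{t>0}\,\frac{\sin(t\omega_a(D))}{\omega_a(D)},$$
where $\vartheta\in C_c^\infty$ equals one on $[0,2]$. Let $P_j=\varphi_j(D)$, $j\ge1$, be a smooth radial partition of unity. Here $\varphi_j$ is supported in $|k|<2^{j+1}$, and also in $|k|>2^{j-1}$ if $j\ge2$. Put
$$\mathcal H_a=L^2([-1,1];H^{-\beta_a}),\qquad \|f\|_*=\sup_{t\in[0,1],\,x}\langle x\rangle^{-1}|f(t,x)|,$$
omitting the weight on the torus.

A *tree* $\sigma$ has a label $j(\sigma)$, a size $S(\sigma)$, and $n(\sigma)$ leaves. Trees are defined recursively.

- The leaf $\bullet_j$ has label and size $j$.
- For an ordered pair $\mathbf s=(\sigma_1,\sigma_2)$ put $J(\mathbf s)=\max(j(\sigma_1),j(\sigma_2))$. For $1\le j\le J(\mathbf s)+2$, the tree $[\mathbf s]_j$ has label $j$ and size $J(\mathbf s)+S(\sigma_1)+S(\sigma_2)$.

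All labels in $\sigma$, and $n(\sigma)$, are at most $S(\sigma)$.

Write $(\bullet_j,\sigma)_a$ for the pair with $\bullet_j$ in slot $a$ and $\sigma$ in slot $\bar a$. For $\mathbf j=(j_1,j_2,j_3)$, the *loop pair* of $(a,\mathbf j,\sigma)$ is
$$\big(\bullet_{j_2},\,[(\bullet_{j_1},\sigma)_a]_{j_3}\big)_a .$$
Let $\mathcal M_{a,\mathbf j}$ be the spatial Fourier multiplier with symbol
$$l\mapsto t\int\varphi_{\mathbf j}(k,l)q_a(k)\,dk,\qquad \varphi_{\mathbf j}(k,l)=\varphi_{j_1}(k)\varphi_{j_2}(k)\varphi_{j_3}(k+l).$$
Then $\sum_{\mathbf j}\mathcal M_{a,\mathbf j}=t\kappa_a$. Each $\mathcal M_{a,\mathbf j}$ is an integral of modulated copies of $P_{j_3}$, so its norm for $\|\cdot\|_*$ is $O(2^{j_1})$.

For $h\in\mathcal H_1\times\mathcal H_2$ define
$$u_a[\bullet_j]=K_aP_j(\xi_a+h_a),\qquad u_a\big[[\mathbf s]_j\big]=K_aP_j\,\rho\,\big(F[\mathbf s]-C[\mathbf s]\big),$$
$$F[\mathbf s]=u_1[\sigma_1]\,u_2[\sigma_2]-\mathcal M_{b,\mathbf j}u_{\bar b}[\sigma],\qquad C[\mathbf s]=\mathbb E\,F[\mathbf s]\big|_{h=0}.$$
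The term with $\mathcal M$ is present only if $\mathbf s$ is the loop pair of some $(b,\mathbf j,\sigma)$. These objects are pathwise defined continuous functions of polynomial growth. By stationarity, $C[\mathbf s]$ depends only on $t$.

We may also use a different shift $h_\ell$ at each leaf $\ell$. Then $u_a[\sigma]$ is affine in each $h_\ell$.

**Proposition 3.** *There are $c,C>0$ such that, for all $R\ge1$ and all trees $\sigma$ of size $S$ with $n$ leaves,*
$$\mathbb E\sup_{\|h_\ell\|\le R}\|u_a[\sigma]\|_*\le(CRS)^{Cn}\,2^{2j(\sigma)-3cS}. \tag{4}$$
*In (B) with $\gamma>3/4$, if $\mathbf s$ is not a pair of leaves, then*
$$\sup_t|C[\mathbf s]|\le(CS)^{Cn}2^{-3cS}, \tag{5}$$
*where $S$ and $n$ are now the totals over the two trees.*

## 3. Proof of Theorem 1 from Proposition 3

Fix an integer $r\ge2+\max|\beta_a|$ and a number $A$ with $c(A/3-3)\ge r+4$.

### The stopping rule

Define *retained* trees recursively. Leaves are retained. A pair $\mathbf s=(\sigma_1,\sigma_2)$ of retained trees is *active* if
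$$S(\sigma_1)+S(\sigma_2)\le AJ(\mathbf s),$$
and *stopped* otherwise. The trees $[\mathbf s]_j$ with $\mathbf s$ active are retained.

**Lemma 4.** *There is $\theta<1$ such that $n(\sigma)\le S(\sigma)^\theta$ for every retained tree.*

*Proof.* Choose $\theta\in(0,1)$ with $2^{1-\theta}\le(1+1/A)^\theta$. If a retained tree has children of sizes $S_1,S_2$, then $S\ge(1+1/A)(S_1+S_2)$. By induction and concavity,
$$n\le S_1^\theta+S_2^\theta\le2^{1-\theta}(S_1+S_2)^\theta\le S^\theta.\qquad\square$$

There are at most $4^nS^{2n}$ trees of size $S$ with $n$ leaves. So there are only $2^{o(S)}$ retained trees of size $S$, and for them the prefactor in (4) is $2^{o(S)}$. All sums over $\sigma$ in this section run over retained trees.

Put
$$z_\sigma^\Lambda=n(\sigma)\,2^{-2j(\sigma)+cS(\sigma)}\sum_a\sup_{\|h_\ell\|\le R}\|u_a[\sigma]\|_* .$$
Changing one leaf at a time shows that $2^{2j(\sigma)-cS(\sigma)}z_\sigma^\Lambda$ bounds both the size and the Lipschitz constant of $h\mapsto u_a[\sigma]$ on the ball of radius $R$.

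Trees with $2^{S(\sigma)+1}\le\Lambda$ have the same value as for $\Lambda=\infty$. By (4), the sum of $\mathbb Ez_\sigma^\Lambda$ over the other trees is $O(\Lambda^{-c})$, which is summable over dyadic $\Lambda$. Thus almost surely, for every integer $R$,
$$Z:=\sup_{\Lambda\le\infty}\sum_\sigma z_\sigma^\Lambda<\infty,\qquad \sum_{2^{S(\sigma)+1}>\Lambda}(z_\sigma^\Lambda+z_\sigma^\infty)\longrightarrow0. \tag{6}$$

### The remainder is smooth

Call $(a,\mathbf j,\sigma)$ *missing* if $\sigma$ is retained but its loop pair is not active. Define
$$\mathcal Q^\Lambda(h)=\sum_{\text{stopped}}u_1[\sigma_1]u_2[\sigma_2]-\sum_{\text{missing}}\mathcal M_{a,\mathbf j}u_{\bar a}[\sigma].$$
Let $\chi\in C_c^\infty(X)$ equal one near the base of the backward light cone of $[0,1]\times B$. By Bernstein's inequality, a stopped pair satisfies
$$\|\chi\,u_1[\sigma_1]u_2[\sigma_2]\|_{L^\infty_tH^r}\lesssim2^{(r+4)J-c(S(\sigma_1)+S(\sigma_2))}z_{\sigma_1}z_{\sigma_2}\le z_{\sigma_1}z_{\sigma_2}.$$

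For a nonzero missing term, the Fourier supports give
$$|j_1-j_2|\le1,\qquad j_3\le\max(j_1,j(\sigma))+2,\qquad j(\sigma)\le\max(j_2,j_3)+2. \tag{7}$$
Let $J^*=\max(j_1,j_2,j_3,j(\sigma))$. By (7), both $(\bullet_{j_1},\sigma)_a$ and the loop pair have $J\ge\max(1,J^*-2)\ge J^*/3$. One of these two pairs is stopped, and its total size is at most $S(\sigma)+3J^*$. Hence $S(\sigma)>(A/3-3)J^*$, and
$$\|\chi\,\mathcal M_{a,\mathbf j}u_{\bar a}[\sigma]\|_{L^\infty_tH^r}\lesssim2^{(r+3)J^*-cS(\sigma)}z_\sigma\le2^{-J^*}z_\sigma .$$

The same bounds hold for Lipschitz constants. So on the ball of radius $R$, the map $\chi\mathcal Q^\Lambda$ is bounded and Lipschitz into $L^\infty_tH^r$, with constants $O((1+Z)^2)$. By (6), it converges uniformly to $\chi\mathcal Q^\infty$.

### The fixed point

Let $w_a$ be the free wave with the regularized data. Let $\eta(t)$ be smooth, zero near $-1$, and one for $t\ge-1/2$. Then $h_a^0=\Box_a(\eta w_a)$ lies in $\mathcal H_a$, depends boundedly and linearly on the data, and satisfies $K_ah_a^0=w_a$ on $[0,1]$.

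Take $R\ge2+\sup_\Lambda\|h^0\|$. For $T$ small in terms of $Z$ and $\chi$, the map
$$g\mapsto1_{[0,T]}\,\chi\,\mathcal Q^\Lambda\big(h^0+(g,g)\big)$$
is a contraction of the unit ball of $L^2_tH^r$, uniformly in $\Lambda\le\infty$. Let $g^\Lambda$ be its fixed point, put $h^\Lambda=h^0+(g^\Lambda,g^\Lambda)$, and define
$$u_a^\Lambda=\sum_\sigma u_a[\sigma](h^\Lambda). \tag{8}$$
We have $\|u_a[\sigma]\|_{C_tH^{-2}(B)}\lesssim2^{-2j(\sigma)}\|u_a[\sigma]\|_*$. So the series converges in $C_tH^{-2}(B)$, and (6) gives $h^\Lambda\to h^\infty$ and $u^\Lambda\to u^\infty$. The limit is defined without reference to the regularization, and it is Lipschitz on bounded sets of data.

### The series solves (3)

Fix $\Lambda<\infty$ and let constants depend on it. Now $h^\Lambda\in L^2_tH^r$.

Let $i$ be the largest leaf label of a tree or pair. Since frequencies add, a nonzero $u_a[\sigma]$ has $2^{j(\sigma)}\lesssim n2^i$, and a nonzero $F[\mathbf s]$ has $2^{J(\mathbf s)}\lesssim n2^i$. At $h=0$ the label $i$ is bounded, and an active pair has $n\le AJ$. Therefore
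$$C^\Lambda:=\sum_{\mathbf s\text{ active}}C[\mathbf s]$$
is a finite sum.

For large $i$, a leaf with label $i$ carries no noise, and the multipliers $\mathcal M$ involving that leaf vanish. Then $u_a[\sigma]$ is linear in the function $P_ih$ at this leaf, whose $\mathcal H$-norm is $O(2^{-2i})$. So for every $\sigma$,
$$\|u_a[\sigma](h^\Lambda)\|_*\lesssim2^{-2i}\,2^{2j(\sigma)-cS(\sigma)}z_\sigma\lesssim z_\sigma .$$
Thus (8) converges absolutely in $\|\cdot\|_*$. By (7), each $\sigma$ has boundedly many nonzero terms $\mathcal M_{a,\mathbf j}u_{\bar a}[\sigma]$. We may therefore rearrange:
$$\sum_{\mathbf s\text{ active}}(F[\mathbf s]-C[\mathbf s])=u_1u_2-t\kappa_1u_2-t\kappa_2u_1-C^\Lambda-\mathcal Q^\Lambda(h^\Lambda).$$
The leaves contribute $K_a(\xi_a+h_a^0+g^\Lambda)$ to (8). Where $\chi=1$ and $0\le t\le T$, the function $g^\Lambda$ cancels $\mathcal Q^\Lambda$. This proves (3). Uniqueness among continuous solutions follows from the local energy inequality and Gronwall's lemma.

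Finally, suppose (5) holds. Pairs of leaves are active, and their constants sum to $\mathbb E[\Psi_1^\Lambda\Psi_2^\Lambda]$. By (5) and Lemma 4, $C^\Lambda-\mathbb E[\Psi_1^\Lambda\Psi_2^\Lambda]$ converges uniformly on $[0,1]$. Adding this difference to $\mathcal Q^\Lambda$ in the fixed-point map gives (3) with the Wick constant. $\square$

## 4. Reduction to diagrams

Each subtree carries a *line*, which stands for the operator $K_aP_j$ at its root. We call $a$ the *type* of the line. Each product vertex has two input lines, of types 1 and 2, and one output line.

A partial pairing of leaves is *admissible* if no subtree has all its leaves paired among themselves. A *loop* consists of a vertex, its parent, and two paired leaves, one attached to each. Except in the scalar case, where types play no role, paired leaves have the same type.

A loop whose leaves have type $a$ acts on its remaining input $w$ by
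$$\widehat{\Sigma w}(t,l)=\rho(t)\int_0^t\!\!\int\varphi_{\mathbf j}(k,l)\frac{\sin((t-s)\omega')}{\omega'}\,\mathcal C(t,s,k)\,dk\;\hat w(s,l)\,ds.$$
Here $\omega=\omega_a(k)$, $\omega'=\omega_{\bar a}(k+l)$, and the covariance of $\Psi_a$ is
$$\mathcal C(t,s,k)=p_a(k)^2\Big(\frac{s\cos((t-s)\omega)}{2\omega^2}-\frac{\cos(t\omega)\sin(s\omega)}{2\omega^3}\Big). \tag{9}$$

Wick's formula gives, at a space-time point $z$,
$$u_a[\sigma](z)=\sum_{\pi\text{ admissible}}\Big\langle\mathcal K_\pi(z),\ :\!\bigotimes_{\ell\text{ unpaired}}(\xi+h_\ell)\!:\Big\rangle. \tag{10}$$
The kernel $\mathcal K_\pi$ is the tree contracted along $\pi$, with each loop replaced by $\Sigma-\rho\mathcal M_{a,\mathbf j}$. The colons Wick-order the factors $\xi$.

To prove (10), argue by induction. The product $u_1[\sigma_1]u_2[\sigma_2]$ yields all pairings that are admissible on both factors. If $\mathbf s$ is the loop pair of $(a,\mathbf j,\sigma)$, the pairings joining its two displayed leaves correspond exactly to the admissible pairings of $\sigma$. The term with $\mathcal M$ therefore renormalizes this loop. Subtracting $C[\mathbf s]$ removes the complete pairings.

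A *diagram* consists of two trees $\sigma_\pm$, rooted at the same point $z$, and a complete admissible pairing of their leaves. Pairs within one tree carry the noise covariance, and loops are renormalized. Pairs joining the two trees carry either the noise covariance or $1_{[-1,1]}(t)\langle D\rangle^{2\beta_a}$. Let $\mathcal A$ be the value of the diagram. Let $S$ and $n$ be its total size and number of leaves.

**Proposition 5.** *There are $c',C>0$ such that*
$$|\mathcal A|\le(CS)^{Cn}\,2^{3j(\sigma_-)-c'S}.$$
*If each tree is replaced by its increment from $z$ to $z+y$, the bound holds with an extra factor $(2^{j(\sigma_-)}|y|)^{1/2}$. In (B) with $\gamma>3/4$, the factor $2^{3j(\sigma_-)}$ can be omitted unless both trees are leaves.*

*Proof of Proposition 3.* In (B), $C[\mathbf s]$ is a sum of at most $n^n$ diagrams. This gives (5).

For (4), expand (10) according to the set of leaves that carry $h$. There are at most $(2n)^n$ terms, each of the form $\langle Y(z),\bigotimes h_\ell\rangle$. Here $Y(z)$ is a Wiener integral of order at most $n$, with values in a Hilbert tensor product of the spaces $\mathcal H_a^*$. Such a term is bounded by $R^n\|Y(z)\|$.

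The Wiener isometry gives
$$\mathbb E\|Y(z)\|^2\le C^nn!\,\|\mathcal K_\pi(z)\|_{\otimes\mathcal H_a^*}^2 .$$
The squared norm on the right is the diagram obtained by joining $\sigma$ to its mirror image along the unpaired leaves. The same holds for increments in $z$.

Proposition 5 thus bounds the size and the $1/4$-Hölder constant of $Y$ in mean square by $(CS)^{Cn}2^{2j(\sigma)-c'S(\sigma)}$. Hypercontractivity upgrades this to a fixed moment $p>4(d+1)$ at a cost $C^n$. Apply Kolmogorov's criterion on unit cubes and sum against $\langle x\rangle^{-p}$. This gives (4) with $c=c'/3$. $\square$

It remains to prove Proposition 5. **From here to the end of Section 8, $\lesssim$ and $\approx$ allow a factor $(CS)^C$.** Such factors are incurred $O(n)$ times.

### The graph and its clusters

Build a graph $G$ from the diagram as follows.

- Replace each loop by a vertex of degree two, called an *insertion*. Its type is the type of its two leaves. Distinct loops share no vertex.
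- End the two root lines at vertices $z_-$ and $z_+$. Join these by an edge $e_*$ with label $j(\sigma_-)$.
- Merge each two paired leaf lines into a *noise edge*. Their labels differ by at most one; keep either.

The remaining lines are *tree edges*. The graph is connected, and all its degrees are two or three. The tree edges and $e_*$ form a spanning tree, so admissibility says exactly that $G$ has no bridge.

The *scale* $N_e$ of an edge is the largest dyadic number such that $e$ lies on a cycle whose labels $j$ all satisfy $2^j\ge N_e$. If $N_e<2^{j(e)}$, then $e$ lies in a cut whose other edges have $2^j\le N_e$. Spatial frequency is conserved across this cut. So, unless $\mathcal A=0$, the frequency on every edge satisfies $\langle k_e\rangle\approx N_e$.

For dyadic $Q\ge2$, a *cluster at scale $Q$* is a connected component of the set of edges with $N_e\ge Q$. Clusters are unions of cycles, so they have no bridges. The cluster containing $e_*$, if there is one, is the *root cluster*. The others are *inner*.

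At every vertex $v$ the two largest edge scales coincide. Call this scale $N_v$, and call the smallest scale $L_v$.

## 5. Two analytic lemmas

**Lemma 6.** *Suppose the two largest of $N_0,N_1,N_2$ are comparable. Put $R=\min(N_1,N_2)$ and $L=\min(N_0,R)$. For $\langle k_0\rangle\approx N_0$, $\mu\ge1$, $\alpha\in\mathbb R$ and $c,\tilde c\in\{c_1,c_2\}$,*
$$\Big|\big\{k:\ \langle k\rangle\approx N_1,\ \langle k_0-k\rangle\approx N_2,\ \big|c|k|\pm\tilde c|k_0-k|-\alpha\big|\le\mu\big\}\Big|\lesssim\mu R^d/L .$$

*Proof.* This is trivial if $L\lesssim1$. Otherwise assume $N_1\le N_2$, and use the coordinates $r_1=|k|$ and $r_2=|k_0-k|$. After integrating over rotations about $k_0$, the volume element is
$$C\varrho^{d-3}\,\frac{r_1r_2}{|k_0|}\,dr_1\,dr_2,$$
where $\varrho\le r_1$ is the distance to the axis. For fixed $r_1$, the variable $r_2$ lies in an interval of length $O(\mu)$. So the measure is $\lesssim\mu R^{d-1}N_2/N_0\approx\mu R^d/L$.

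On the torus, apply this bound to the union of the unit cubes around the lattice points. $\square$

**Lemma 7.** *There is $\delta>0$ with the following property. For an insertion of type $a$ with $M=2^{j_1}$, and an input $w$ of spatial frequency $\langle l\rangle\approx N$,*
$$\|(\Sigma-\rho\mathcal M_{a,\mathbf j})w\|_{L^2_{t,x}}\lesssim N^{1-2\gamma_a}(1+M/N)^{-\delta}\big(\|w\|_{L^2}+N^{-1}\|\partial_tw\|_{L^2}\big).$$

*Proof.* Fix $l$, put $N=\langle l\rangle$, and drop the index $a$. Recall that $2\beta+d=5-2\gamma$.

We use the following fact. Suppose each level set $\{|\Phi-\tau|\le1\}$ meets the support of $b$ in measure at most $V$. Then convolution in time with $\rho(t)\int b(k)e^{it\Phi(k)}dk$ has $L^2$ operator norm at most
$$C\sup_\tau\int|b|\langle\tau-\Phi\rangle^{-1}dk\lesssim V\sup|b| . \tag{11}$$
The logarithm lost here is $O(S)$.

Absolute values bound the contribution of the second term in (9) by $M^{2-2\gamma}/(M+N)$. The first term in (9) yields operators of the form (11), with $\Phi=\pm\omega'\pm\omega$, acting on $sw(s)$. Let $C_0$ be a large constant.

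*Case $M\le C_0N$.* If $M\le C_0$, then $\|\Sigma\|\lesssim N^{-1}$ directly. Otherwise let $N'=2^{j_3}$. The masses change $\Phi$ by $O(1)$, so Lemma 6 and (11) bound the first term by
$$M^{2\beta-2}\min(M,N')^{d-1}/N'\lesssim M^{2-2\gamma}/N .$$
For $j_3=1$ this bound follows by taking absolute values. Hence $\|\Sigma\|\lesssim N^{1-2\gamma}$, because $\gamma\le1$. In (A) we also have $\|\mathcal M_{a,\mathbf j}\|\lesssim M^{1-2\gamma}\lesssim N^{1-2\gamma}$, because $\gamma\le1/2$.

*Case $M>C_0N$, regime (B).* It suffices to prove $\|\Sigma\|\lesssim M^{1-2\gamma}$, since $\gamma>1/2$. The amplitude $b=\varphi_{\mathbf j}p^2/(\omega^2\omega')$ is $O(M^{2\beta-3})$.

The radial derivative of $\omega'+\omega$ is bounded away from zero. So is that of $\omega'-\omega$ if $c_1\ne c_2$. For these phases $V\lesssim M^{d-1}$, and (11) gives the claim.

If $c_1=c_2$, there remains the kernel $\int b(k)\sin(t(\omega'-\omega))\,dk$. Replacing $\omega'$ by $\omega_a(k+l)$ in the phase costs $M^{2\beta-3}M^dM^{-1}=M^{1-2\gamma}$. The new phase changes sign under $k\mapsto-k-l$. So $b$ may be replaced by
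$$\tfrac12\big(b(k)-b(-k-l)\big)=O(M^{2\beta-3}N/M).$$
Lemma 6 gives $V\lesssim M^d/N$, and (11) again gives $M^{1-2\gamma}$.

*Case $M>C_0N$, regime (A).* Now $|\omega'\pm\omega|\approx M$, and we integrate by parts once in $s$. The second term of (9) then contributes $\lesssim M^{-2\gamma}\|w\|_{H^1_t}$.

For the first term, write $\sin((t-s)\omega')\cos((t-s)\omega)=\partial_s[E(t-s)]$, where
$$E(t)=\frac12\sum_\pm\frac{\cos(t(\omega'\pm\omega))}{\omega'\pm\omega},\qquad E(0)=\frac{\omega'}{\omega'^2-\omega^2}.$$
By (11), with $V\lesssim M^{d-1}$, the integral containing $\partial_s(sw)$ is $\lesssim M^{-2\gamma}\|w\|_{H^1_t}$. The boundary term at $s=0$ vanishes. The boundary term at $s=t$ is
$$t\,\hat w(t,l)\int\frac{\varphi_{\mathbf j}\,p^2}{2\omega^2(\omega'^2-\omega^2)}\,dk .$$
Its integrand equals $\varphi_{\mathbf j}q_a(1+O(N/M))$. So this term differs from $\mathcal M_{a,\mathbf j}w$ by $O(M^{-2\gamma}N\|w\|_{L^2})$. This proves the claim with any $\delta\le2\gamma$. $\square$

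## 6. A diagram as a product of operators

**Lemma 8.** *The vertices of $G$ can be totally ordered, from $z_-$ to $z_+$, so that the following holds in every cluster $H$. Each vertex except the first has an earlier neighbour in $H\setminus\{e_*\}$, and each vertex except the last has a later one.*

*Proof.* We prove a stronger statement by induction on the cluster $H$. If $e_*\in H$, let $(s,t)=(z_-,z_+)$ and $e=e_*$. Otherwise let $s\ne t$ be any two vertices of degree two in $H$, and add an auxiliary edge $e=st$. We claim that $H$ has an order from $s$ to $t$ which works for $H$ and for all clusters inside it.

The maximal clusters properly contained in $H$ are vertex-disjoint. Contract each to a point, and call the vertices of the resulting graph *nodes*. This graph is connected and has no bridge. By the ear decomposition theorem, it is built from an initial cycle by successively adding ears. An ear is a path, possibly closed, with old ends and new interior nodes. Choose the initial cycle through $e$. If $e$ was contracted, start instead from the node containing it, ordered by induction.

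Every other node is traversed by the cycle or ear that introduces it. If the node is a cluster, each of its vertices has at most one edge outside it. Its entry and exit vertices are therefore distinct and have degree two in it. Order the node from entry to exit by induction.

List the nodes of the initial cycle from $s$ to $t$. Every listed vertex has at least two edges already used, and all degrees are at most three. So the next ear ends at two distinct listed vertices $x<y$. Insert its nodes immediately after $x$, in the order in which the ear visits them starting from $x$. Repeating this for each ear proves the claim. $\square$

Orient every edge except $e_*$ by this order. Each cluster then has exactly one source and one sink. Each trivalent vertex has one line on one side, called its *single* line, and two lines on the other side.

### Modulations

For $\zeta=(\tau,k)$ put
$$\Omega_a(\zeta)=1+\big||\tau|-c_a|k|\big|,\qquad\Omega=\min(\Omega_1,\Omega_2).$$
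The space-time symbol of $K_a$ satisfies $|\hat K_a|\le C\langle k\rangle^{-1}$ and $|(\omega_a^2-\tau^2)\hat K_a|\le C$. Hence $|\hat K_a|\le C\langle\zeta\rangle^{-1}\Omega_a^{-1}$.

Split each line $e$ of type $a$ into the sets $U_e$ on which
$$\Omega\in[\mu_e,2\mu_e),\qquad\Omega_a\in[\mu_e/\varepsilon_e,\,2\mu_e/\varepsilon_e),$$
with $\mu_e\ge1\ge\varepsilon_e$ dyadic. Each $\varepsilon_e$ takes $O(S)$ values. Put $\bar\mu_e=\min(\mu_e,2^S)$ and $\nu_e=N_e/(N_e+\bar\mu_e)$. On $U_e$,
$$|\hat K_a|\lesssim N_e^{-1}\,\varepsilon_e\,\big(\mu_e^{-1/2}\nu_e^{1/2}\big)^2\,(\bar\mu_e/\mu_e). \tag{12}$$

Give one factor $\mu_e^{-1/2}\nu_e^{1/2}$ to each end of the line. Reserve $(\bar\mu_e/\mu_e)^{1/2}$ for the sum over $\mu_e$, which then costs $O(S)$. The decomposition converges because $\hat K_a$ is integrable in $\tau$. It remains to bound one piece, with all $\mu_e$ and $\varepsilon_e$ fixed.

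Attach a copy of $L^2(\mathbb R\times X)$ to each line. Reading the vertices in order writes the piece as a composition of vertex and edge operators, tensored with identities. So the piece is bounded by the product of their norms. We estimate these norms, including the factors $\mu^{-1/2}$ given to each vertex.

**Roots.** The vertices $z_\pm$ are vectors of norm $\lesssim N_{e_*}^{d/2}$. An increment multiplies such a vector by at most $C(|y|\langle\zeta\rangle)^{1/4}$. The available factor $(\nu\bar\mu/\mu)^{1/2}\approx(1+\mu/N)^{-1/2}$ reduces this to $(|y|N_{e_*})^{1/4}$. This accounts for the increment statement in Proposition 5.

**Insertions.** The input line supplies $\mu^{-1/2}(1+\mu/N)^{-1/2}$, which absorbs the factor $1+\mu/N$ from Lemma 7. The norm is therefore
$$\lesssim N_v^{1-2\gamma_a}(1+M_v/N_v)^{-\delta}\,\mu_{\rm out}^{-1/2}. \tag{13}$$

**Trivalent vertices.** Number the lines $0,1,2$, with $0$ single, and put $R_v=\min(N_1,N_2)$. The norm is $\lesssim B_vg_v$, where
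$$B_v=R_v^{d/2}L_v^{-1/2},\qquad g_v=\mu_0^{-1/2}\Big(1+\frac{\mu_1+\mu_2}{L_v}\Big)^{-1/2}. \tag{14}$$

To see this, note that without its weights the operator, or its transpose, is
$$f\mapsto1_{U_1}(\zeta_1)1_{U_2}(\zeta_2)\,\widehat{\rho f}(\zeta_1+\zeta_2).$$
Its squared norm is at most $C\sup|U_1\cap(\zeta-U_2)|$, where $\zeta$ has spatial frequency $\approx N_0$. Integrating first in $\tau_1$ and then using Lemma 6 bounds this by
$$\min(\mu_1,\mu_2)\,R_v^d\,\min\big(1,(\mu_1+\mu_2)/L_v\big).$$
Dividing by $\mu_0\mu_1\mu_2$ gives (14).

We need a second bound. Let $\lambda_v=1+\inf|\tau_1+\tau_2-\tau_0|$, where the infimum runs over $\zeta_i\in U_i$ with $k_0=k_1+k_2$. Since $|\hat\rho(\lambda)|\le C\langle\lambda\rangle^{-1}$, the Hilbert–Schmidt bound in the time frequencies shows that the weighted norm is also
$$\lesssim R_v^{d/2}/\lambda_v=B_v\,L_v^{1/2}/\lambda_v. \tag{15}$$

## 7. Power counting

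A covariance operator on a noise edge has norm $\lesssim N_e^{2\beta_a}$, and $2\beta_a-2=3-d-2\gamma_a$. Discarding factors that are at most one, each piece is bounded by $(CS)^{Cn}\mathcal B$, where
$$\mathcal B=N_{e_*}^d\prod_{\text{trivalent}}B_v\prod_{\text{tree edges}}N_e^{-1}\prod_{\text{noise edges}}N_e^{3-d-2\gamma_a}\prod_{\text{insertions}}N_v^{1-2\gamma_a}(1+M_v/N_v)^{-\delta}.$$
Write each scale $N$ as a product of factors $2$, one for each dyadic $Q\in[2,N]$. Then
$$\mathcal B=\prod_H2^{\deg H}\prod_{\text{insertions}}(1+M_v/N_v)^{-\delta},$$
where $H$ runs over the clusters at all scales.

To compute $\deg H$, introduce the following counts.

- $P$, $E$, $I$ are the numbers of noise edges, tree edges and insertions of $H$.
- $V$ is the number of vertices of degree three in $H$.
- $o$ is the number of components of $H$ after its noise edges are deleted.
- $i$ is the number of input lines of vertices of $H$ that do not belong to $H$.
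- $\Gamma$ is the sum of $\gamma_a$ over the noise edges and insertions of $H$.

Each vertex of degree three in $H$ contributes $(d-1)/2$ to $\deg H$. The source and the sink contribute $d/2$ each. Every other trivalent vertex has $R_v=L_v<Q$ and contributes nothing. Thus
$$\deg H=d+\tfrac{d-1}2V-E-(d-3)P+I-2\Gamma .$$

Computing the cycle rank of $H$ in two ways gives $V/2=P-o$. Let $V'$ be the number of vertices of $H$ with two inputs, counting $z_-$ and $z_+$ together as one such vertex. Then $V'+I=E+o$ and $2V'+I=E+2P+i$. So $2P-E+I=2o-i$, and
$$\deg H=3-(d-3)(o-1)-i-2\Gamma. \tag{16}$$
The cluster has $|H|\le2P+I+i$ vertices. Hence $\deg H\le3-c_0|H|$ for some $c_0>0$.

An inner cluster has exactly $o+i$ outgoing half-edges. Since $G$ has no bridge, $o+i\ge2$.

### Regime (B)

Let $H$ be inner. If $P+I\ge2$, then (16) gives $\deg H\le3-4\gamma$. When $d\ge4$ it also gives $\deg H\le4-o-i-4\gamma\le2-4\gamma$.

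If $P+I=1$, then $P=o=1$. The case $i=1$ would be a loop, and all loops have been replaced. So $i\ge2$ and $\deg H\le1-2\gamma$.

In every case $\deg H$ is at most a fixed negative number.

### Regime (A)

Call an inner cluster *special* if $o+i=2$ and all its noise edges and insertions have the same type. The next lemma is proved in Section 8.

**Lemma 9.** *In (A), the bound for each piece can be multiplied by $\prod_{H\text{ inner}}2^{-o(H)-1_{\{H\text{ special}\}}}$.*

After this gain, the exponent of an inner cluster is at most
$$3-o-i-2\Gamma-1_{\{H\text{ special}\}}.$$
If $o+i\ge3$ or $H$ is special, this is at most $-2\Gamma\le-2\min\gamma_a$. Otherwise both types occur, and it is at most $1-2(\gamma_1+\gamma_2)<0$.

### Proof of Proposition 5

In both regimes, the exponent of an inner cluster is at most a fixed negative number and at most $3-c_0|H|$. So it is at most $-\alpha|H|$ for some $\alpha\in(0,c_0]$. Root clusters occur only for $Q\le N_{e_*}\le2^{j(\sigma_-)}$. Therefore
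$$|\mathcal A|\le(CS)^{Cn}\,2^{3j(\sigma_-)}\prod_vN_v^{-\alpha}\prod_{\text{insertions}}(1+M_v/N_v)^{-\delta}.$$
By the definition of size,
$$S\le C\sum_v\log N_v+C\sum_{\text{insertions}}\log(1+M_v/N_v)+Cn\log S .$$
This proves the main bound.

Finally assume (B) with $\gamma>3/4$. By (16), a root cluster also has uniformly negative degree unless $P=o=1$, $I=0$ and $i\le1$. If $i=1$, then $G$ has a bridge. If $i=0$, then $H=G$ and both trees are leaves. Outside this last case, the factor $2^{3j(\sigma_-)}$ is unnecessary. $\square$

## 8. The gain from distinct speeds: proof of Lemma 9

### Where the gain comes from

Call a trivalent vertex *descending* if its output has smaller scale than its inputs. In an inner cluster at scale $Q$, each of the $o$ components has a top vertex $v$. This vertex is descending and satisfies $L_v<Q\le N_v$. So a factor $L_v/N_v$ at every descending vertex supplies all the factors $2^{-o(H)}$.

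Now let $H$ be special, with noise edges and insertions of type $a$. Every vertex of $H$ has an input of type $\bar a$. Following these inputs downwards, we must eventually leave $H$. So $i\ge o$, which forces $o=i=1$.

It follows that all vertices of $H$ lie on one path of lines of type $\bar a$, and that their other inputs are leaves. Call the bottom vertex $w$ of this path *special*. Its input of type $\bar a$ lies outside $H$. Its other two lines lie in $H$: a leaf line of type $a$ and an output of type $\bar a$.

The parent $w'$ of $w$ is not the top of $H$, since otherwise $H$ would be a loop. Thus the output of $w'$ lies in $H$. If $w'$ is descending, then $N_{w'}=N_w$, and the scale of $H$ lies in $(L_w,L_{w'}]$. In that case the single factor
$$L_w/N_w=(L_w/L_{w'})(L_{w'}/N_{w'})$$
pays both for $w'$ and for all special clusters with bottom $w$.

Let $\mathcal F$ consist of all special vertices and all descending vertices without a special child. It suffices to gain $L_v/N_v$ at each $v\in\mathcal F$.

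Each $v\in\mathcal F$ has a low line $f$ of scale $L=L_v$, and two high lines $e,e'$ of scale $N=N_v$ and of different types. By construction, no line is a high line of two vertices of $\mathcal F$. So $v$ may use the factor $\varepsilon_e\varepsilon_{e'}$ in (12).

### Nonresonance

Choose frequencies that nearly attain the infimum defining $\lambda_v$. The pairs $(|\tau|,|k|)$ on $e$ and $e'$ then differ by $\lesssim L+\mu_f+\lambda_v$. The functions $\Omega$ and $\Omega_a$ are Lipschitz in $(|\tau|,|k|)$. Also $\Omega_1+\Omega_2\gtrsim|k|$, because $c_1\ne c_2$. Hence
$$N\lesssim\mu_e/\varepsilon_e+\mu_{e'}/\varepsilon_{e'}+L+\mu_f+\lambda_v, \tag{17}$$
$$\max(\mu_e,\mu_{e'})\lesssim\min(\mu_e,\mu_{e'})+L+\mu_f+\lambda_v. \tag{18}$$
Put
$$Y=\min(N,\ L+\mu_e+\mu_{e'}+\mu_f+\lambda_v).$$
By (17), $\varepsilon_e\varepsilon_{e'}\lesssim Y/N$. It remains to gain $L/Y$ relative to $B_v$.

We gain the stronger factor $(L/Y)D_v$, where
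$$D_v=\begin{cases}\min(\mu_f,L)^{-1/2}&\text{if $f$ is single at }v,\\ 1&\text{otherwise.}\end{cases}$$
The factor $D_v$ is kept for the parent of $v$. By (18), one of four cases occurs.

**(a) $L\gtrsim Y$.** Use $g_v\le D_v$.

**(b) $\lambda_v\gtrsim Y$.** Use (15). It gives $L^{1/2}/Y\le(L/Y)D_v$.

**(c) $\mu_f\gtrsim Y$.** By (14), $g_v\lesssim(L/Y)^{1/2}D_v$. This end of $f$ also supplies $\nu_f^{1/2}\lesssim(L/Y)^{1/2}$.

**(d) $\mu_e,\mu_{e'}\gtrsim Y$.** If $f$ is not single, (14) gives $g_v\lesssim L^{1/2}/Y$, which suffices. If $f$ is single, then $g_v\lesssim(L/Y)^{1/2}D_v$, and we need one more factor $(L/Y)^{1/2}$.

If $e$ or $e'$ is a leaf line, take the unused factor $\mu^{-1/2}$ at its noise end.

Otherwise $v$ is descending and both its inputs are tree edges. Let $H$ be the cluster containing $v$ at scale $2L$. Since $f$ is single, $v$ is the first or the last vertex of $H$. By symmetry, suppose it is the last, and let $v'$ be the preceding vertex of $H$.

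By Lemma 8, $v'$ is joined to $v$. So $v'$ is a child of $v$, say along $e$. Any other line from $v'$ to a later vertex lies outside $H$. Therefore either $e$ is single at $v'$, or $L_{v'}\le L$. There are three possibilities.

- If $v'$ is an insertion, (13) supplies $\mu_e^{-1/2}\lesssim Y^{-1/2}$.
- If $v'$ is trivalent and not in $\mathcal F$, its unused factor satisfies $g_{v'}\le(L/\mu_e)^{1/2}\lesssim(L/Y)^{1/2}$.
- If $v'\in\mathcal F$, then it is descending, because $v$ has no special child. So $L_{v'}=N>L$, and $e$ is single at $v'$. Its reserved factor is $D_{v'}=\min(\mu_e,N)^{-1/2}\lesssim Y^{-1/2}$.

Each vertex has only one parent, so no factor is used twice. This proves Lemma 9 and completes the proof of Theorem 1. $\square$

## 9. Proof of Proposition 2

Test $\Psi_1^\Lambda\Psi_2^\Lambda$ against $\psi(t)\phi(x)$, with nonzero $\psi\in C_c^\infty(0,1)$ and $\phi\in C_c^\infty(X)$. The result lies in the second chaos. Its variance is
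$$\iint p_1^\Lambda(k)^2\,p_2^\Lambda(l-k)^2\,|\hat\phi(l)|^2\int_0^1\!\!\int_0^1|\mathcal I|^2\,ds\,ds'\,dk\,dl,$$
where, with $\omega=\omega_1(k)$ and $\omega'=\omega_2(l-k)$,
$$\mathcal I=\int_{\max(s,s')}^1\psi(t)\,\frac{\sin((t-s)\omega)}{\omega}\,\frac{\sin((t-s')\omega')}{\omega'}\,dt .$$
Restrict $l$ to a bounded set on which $\hat\phi$ has positive $L^2$ norm, and take $|k|$ large. Both $|\omega\pm\omega'|$ are then comparable to $|k|$. For $s<s'$, two integrations by parts give
$$\mathcal I=\psi(s')\,\frac{\sin((s'-s)\omega)}{\omega(\omega'^2-\omega^2)}+O(|k|^{-4}).$$
So the variance is at least a positive constant times
$$\int_{C\le|k|\le\Lambda/2}|k|^{2\beta_1+2\beta_2-6}\,dk .$$
In three dimensions this diverges when $\beta_1+\beta_2\ge3/2$. Subtracting terms in lower chaoses can only increase the second moment. Hypercontractivity and the Paley–Zygmund inequality then rule out tightness. $\square$
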